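# Derivation of Batchelor's formula for the viscosity of Brownian hard spheres in a Stokes flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider rigid Brownian spheres in a Stokes fluid, with exact many-body hydrodynamic interactions and without any separation assumption. We prove that, at small volume fraction $\phi$, the zero-frequency Green–Kubo viscosity stays finite in the thermodynamic limit and equals $1+\frac52\phi+b\phi^2+o(\phi^2)$. Here $b$ is the coefficient predicted by Batchelor in 1977, including its Brownian part.

The Brownian stress is an Itô–Stratonovich correction, given by a shape derivative of the Stokes problem. We control it in a negative Sobolev norm on configuration space, uniformly in the volume.

*Keywords:* Stokes flows, Brownian particles, effective viscosity, Green–Kubo formula, lubrication

*MSC:* 76T20, 76M50, 76D07, 60K35

## 1 Introduction

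A suspension of rigid spheres is more viscous than its solvent. If the spheres are Brownian and the flow is slow enough to keep them near thermal equilibrium, the ratio of the two viscosities is expected to satisfy
$$\eta=1+\tfrac52\phi+(b_H+b_B)\phi^2+o(\phi^2), \tag{1.1}$$
where $\phi$ is the volume fraction. The linear term is Einstein's. The hydrodynamic coefficient $b_H$ was computed by Batchelor and Green [BG72]. The Brownian coefficient $b_B$ was found by Batchelor [Bat77], who obtained $b_H+b_B\approx6.2$. More accurate two-sphere data give $b_H\approx5.00$ and $b_B\approx0.91$, see [CF88].

The two coefficients are of a different nature. The first describes the instantaneous response of a given configuration. The second describes how the flow distorts the law of the configuration and how diffusion restores it, so it involves the many-body dynamics for arbitrarily long times. In this paper we prove (1.1) from the many-body model.

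### 1.1 Previous mathematical results

Einstein's formula has been justified for prescribed configurations in, among others, [NS20, HW20, GH21, DG23a]. The second order term for prescribed configurations is the subject of [GH20, GM22, Ger21], and [DG23a] treats all orders. These results concern $b_H$. Batchelor's formula for the settling speed, also a static quantity, is proved in [DG26].

Höfer, Leocata and Mecherbet [HLM22] derived the elastic stress of non-spherical Brownian particles. Their particles have fixed, well-separated centers and independent orientations, and the volume fraction tends to zero with the number of particles. Doi-type models are also studied in [Due24]. Three-body corrections to the Brownian viscosity in the model without hydrodynamic interactions are considered in [OLX26].

To our knowledge, neither the coefficient $b_B$ nor the finiteness of $\eta$ has been obtained rigorously in the presence of hydrodynamic interactions.

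### 1.2 Heuristics

We start from the mechanism of [HLM22]. A force on the particles creates a stress which is linear in the force, with a coefficient that depends on the configuration. The thermal force is centered, but it also moves the configuration. The product of force and coefficient therefore has an Itô–Stratonovich correction, which is a derivative of the Stokes solution with respect to the configuration. For one sphere this correction vanishes. A pair of spheres, however, behaves like an elongated particle of variable length.

More precisely, let $M$ be the mobility matrix, and let $V^E$ be the particle velocities, relative to the imposed flow, caused by a unit shear. By reciprocity, forces $F$ create the stress $-V^E\cdot F$. In equilibrium the configuration $X$ is a diffusion with generator $\operatorname{div}(M\nabla)$, and the thermal force is $M^{-1}\circ\dot X$. For any vector field $V$ on configuration space we have, formally,
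$$\int_0^tV\cdot M^{-1}\circ dX=\text{martingale}+\int_0^t\operatorname{div}V(X_\tau)\,d\tau. \tag{1.2}$$
The Brownian stress is thus $-\operatorname{div}V^E$, in agreement with [Bat77].

As in [HLM22], we compare the many-body Stokes flow with a superposition of few-body flows. There, the derivative of the error is bounded pointwise by the method of reflections. This needs separated particles, whereas $b_B$ comes from close pairs. We therefore use (1.2) in the opposite direction. We construct a velocity field $V$ which approximates the steady motion of the spheres and whose correction $\operatorname{div}V$ is explicit. This correction vanishes on clusters of one or two spheres, and we estimate the rest in a negative norm.

### 1.3 Formal statement of the main results

We define the viscosity $\eta_L(s)$ on a torus of side $L$ by the Green–Kubo formula with Laplace parameter $s>0$. Theorem 3.1 states that (1.1) holds when first $L\to\infty$ and then $s\to0$.

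The main difficulty is that the resolvent of the generator is unbounded as $s\to0$. A three-body error which is small in $L^2$ could therefore still contribute an infinite viscosity. Theorem 3.2 excludes this, although the mobility degenerates at contact and clusters of every size occur.

### 1.4 Organization of the rest of the paper

- Section 2 introduces the model and the two-sphere coefficients.
- Section 3 contains the main results, two auxiliary lemmas and an outline of the proof.
- Sections 4–6 contain the proofs. The auxiliary lemmas are proved in the appendices.

## 2 The microscopic model

### 2.1 The particles

We set the particle radius, the solvent viscosity and the thermal energy equal to $1$. Let $\Lambda=\mathbb R^3/(L\mathbb Z)^3$, $B_R=B(0,R)$ and $B=B_1$. A configuration $X=(x_1,\dots,x_N)$ describes spheres $\mathcal B_i=B(x_i,1)$ with gaps $h_{ij}=|x_i-x_j|-2$.

Let $\Omega_N\subset\Lambda^N$ be the open set on which all gaps are positive, and let $\Omega$ be the disjoint union of the $\Omega_N$. Functions on $\Omega$ are taken symmetric, and we write $X+x$ and $X-x_i$ for the insertion and removal of a particle.

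The equilibrium measure $\mathbb P$ is the Poisson process of intensity $z$ conditioned on $\Omega$. It has constant density on each $\Omega_N$. For small $z$, the density $\rho_L=L^{-3}\mathbb EN$ has a limit $\rho=z+O(z^2)$ as $L\to\infty$ (see Appendix A). We put $\phi=|B|\rho$.

### 2.2 The mobility matrix

We fix the strain $E=\frac12(e_1\otimes e_2+e_2\otimes e_1)$. Let $H$ be the space of divergence-free fields in $H^1(\Lambda)$ with zero mean, with scalar product $\langle U,U'\rangle=\int\nabla U:\nabla U'$ and norm $\|\cdot\|$. Define
$$\mathcal A=\{U\in H:\operatorname{sym}\nabla U=-E\text{ in each }\mathcal B_i\},\qquad \mathcal A_0=\{U\in H:\operatorname{sym}\nabla U=0\text{ in each }\mathcal B_i\},$$
and $V(U)=(U(x_i))_i$. Thus $U\in\mathcal A$ means that $Ex+U$ is rigid in every sphere.

The element $U^E\in\mathcal A$ of least norm is the Stokes flow around force-free and torque-free spheres. We set $\mathcal D=\|U^E\|^2$ and $V^E=V(U^E)$. The mobility matrix is given by
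$$F\cdot MF=\max_{U\in\mathcal A_0}\big(2F\cdot V(U)-\|U\|^2\big). \tag{2.1}$$
Since $U^E\perp\mathcal A_0$,
$$\min_{U\in\mathcal A}\big(\|U\|^2+2F\cdot V(U)\big)=\mathcal D+2F\cdot V^E-F\cdot MF. \tag{2.2}$$

### 2.3 The dynamics

At shear rate $\dot\gamma$, in coordinates that follow the imposed flow, the density $p$ of the configuration solves the Smoluchowski equation
$$\partial_tp+\dot\gamma\operatorname{div}(V^Ep)=\operatorname{div}(M\nabla p).$$
The shear stress is the average of $\dot\gamma(1+L^{-3}\mathcal D)+L^{-3}\Sigma$, where $\Sigma=-\operatorname{div}V^E$.

Linearizing at equilibrium with $\dot\gamma$ proportional to $e^{st}$ gives the Green–Kubo formula (see [Bra93, NB98])
$$\eta_L(s)=1+L^{-3}\mathbb E\mathcal D+L^{-3}\mathbb E\big[\Sigma\,(s-\operatorname{div}M\nabla)^{-1}\Sigma\big]. \tag{2.3}$$

### 2.4 The two-sphere coefficients

We use the same scalar product for divergence-free fields in $\dot H^1(\mathbb R^3)$. The classical flow $u^0$ around one sphere (see [KK91]) satisfies
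$$u^0=-Ex\ \text{ in }B,\qquad\langle u^0,\psi\rangle=-5\int_BE:\nabla\psi,\qquad d_0:=\|u^0\|^2=\tfrac52|B|. \tag{2.4}$$

For $r\in\mathcal O=\{|r|>2\}$, place two spheres at $\pm r/2$. Call $u$ *admissible* if $\operatorname{sym}\nabla u=-E$ in both, and put $v(u)=u(r/2)-u(-r/2)$. Let $u_{r,F}$ be the admissible minimizer of $\|u\|^2+2F\cdot v(u)$. As in (2.2), the minimum has the form
$$d(r)+2F\cdot v^E(r)-F\cdot\mu(r)F,\qquad\text{and}\qquad v(u_{r,F})=v^E-\mu F.$$
Here $\mu$ is the relative mobility of the pair. By symmetry $u_{r,F}$ is an odd function of $x$. We define
$$b_H=\lim_{K\to\infty}b_H(K),\qquad b_H(K)=\frac52+\frac1{2|B|^2}\int_{2<|r|<K}(d(r)-2d_0)\,dr, \tag{2.5}$$
$$b_B=\frac{\beta}{2|B|^2},\qquad\beta=\sup_{g\in C_c^\infty(\mathcal O)}\int_{\mathcal O}\big(2v^E\cdot\nabla g-\nabla g\cdot\mu\nabla g\big)\,dr. \tag{2.6}$$
Formula (2.5) is the renormalized integral of [BG72]. The Euler–Lagrange equation of (2.6), $\operatorname{div}(\mu\nabla g)=\operatorname{div}v^E$, is the pair equation of [Bat77].

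## 3 Main results

### 3.1 Notion of viscosity

Let $\mathcal E(G)=\mathbb E[\nabla G\cdot M\nabla G]$. We give a meaning to (2.3) through the variational formula for the resolvent of the Friedrichs extension:
$$L^3(\eta_L(s)-1)=\mathbb E\mathcal D+\sup_{G\in C_c^\infty(\Omega)}\big(2\mathbb E[V^E\cdot\nabla G]-\mathcal E(G)-s\mathbb EG^2\big). \tag{3.1}$$
This quantity increases as $s$ decreases. We set
$$\underline\eta=\lim_{s\downarrow0}\liminf_{L\to\infty}\eta_L(s),\qquad\overline\eta=\lim_{s\downarrow0}\limsup_{L\to\infty}\eta_L(s).$$

### 3.2 Convergence results

**Theorem 3.1.** *The limit in (2.5) exists and $b_B$ is finite. There is $z_0>0$ such that $\overline\eta<\infty$ for $z\le z_0$. As $z\to0$, both $\underline\eta$ and $\overline\eta$ equal*
$$1+\tfrac52\phi+(b_H+b_B)\phi^2+o(\phi^2).$$

Let $\|f\|_{-1,s}$ be the smallest constant such that
$$|\mathbb E[fG]|\le\|f\|_{-1,s}\big(\mathcal E(G)+s\mathbb EG^2\big)^{1/2}$$
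for all $G\in C^1_b(\Omega)$. Note that $\|f\|_{-1,s}\le s^{-1/2}(\mathbb Ef^2)^{1/2}$.

A function $f$ has *range* $R$ if it depends only on $X\cap B_R$. It is *odd* if $f(\sigma X)=-f(X)$, where $\sigma$ is the reflection $x\mapsto x-2(x\cdot e_1)e_1$. Odd functions have mean zero. We write $f^\Lambda(X)=\int_\Lambda f(\tau_xX)\,dx$, where $\tau_x$ is the translation by $-x$.

**Theorem 3.2.** *There are $z_0,C,A>0$ with the following property. Let $z\le z_0$, and let $f$ be odd, of range $R\ge1$, with $|f|\le1$ and $\mathbb P(f\ne0)\le p$ for all large $L$. Then, for every $s>0$,*
$$\limsup_{L\to\infty}L^{-3/2}\|f^\Lambda\|_{-1,s}\le CR^Ap^{2/5}.$$

### 3.3 Notation

- We write $\|\cdot\|_p$ for the norm of $L^p(\mathbb P)$. The constants $c,C,A$ are universal and may change from line to line. The torus is always taken large.
- We put $\ell=\lfloor\log^2L\rfloor$. A quantity is *negligible* if it decays faster than every power of $L$.
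- We set $\lambda_x=1$ if $X+x\in\Omega$, in which case $x$ is called *free*, and $\lambda_x=0$ otherwise. We define
$$\mathsf D_xf=f(X+x)-f(X),\qquad\mathsf D^*a=\sum_ia(x_i,X-x_i)-z\int_\Lambda\lambda_xa(x,X)\,dx.$$
- A *field of range $R$* is a function $a(x,X)=a(0,\tau_xX)$ such that $a(0,\cdot)$ has range $R$.
- We write $\rho_L(S)$ for the correlation function at a finite set $S$.

### 3.4 Outline of the proof of the main results

In Section 4 we construct a superposition $W$ of one-sphere and two-sphere flows, and a field $U\in\mathcal A$ close to it. In Section 6 we show that (3.1) differs from an explicit quantity only by errors that involve $U-W$ and $\operatorname{div}V(U)$. This is a version of the hypercircle argument of [PS47].

Theorem 3.2 is proved in Section 5. We first solve the Poisson equation for the birth-and-death dynamics, which has a spectral gap. We then replace births and deaths by the transport of one particle over long distances, which has finite cost in three dimensions. This is in the spirit of the $H^{-1}$ estimates for lattice gases in [EMY94] and of the moving particle lemma in [Qua92]. To pass an obstacle, we cut it along a plane and pull the two halves apart.

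We use the following two lemmas, which are essentially known.

**Lemma 3.3.** *For $z\le z_0$ the following holds.*

1. *We have $\mathbb E\sum_ia(x_i,X-x_i)=z\mathbb E\int\lambda_xa\,dx$, and hence $\mathbb E[G\,\mathsf D^*a]=z\mathbb E\int\lambda_xa\,\mathsf D_xG\,dx$. Moreover $\rho_L(S)\le z^{|S|}$, and $\mathbb P$ is stochastically dominated by the Poisson process.*
2. *We have $\operatorname{Var}f\le2z\mathbb E\int\lambda_x|\mathsf D_xf|^2dx$, also for Hilbert-valued $f$. If $|\mathsf D_xf|\le\kappa(x)$, then $\|f-\mathbb Ef\|_p\le C_p(\|\kappa\|_{L^2}+\|\kappa\|_{L^\infty})$ for $p<\infty$.*
3. *If $a$ is a field of range $R\ge1$ with mean zero, then*
$$\Big\|\int\kappa a\Big\|_2\le CR^3\|\kappa\|_{L^2}\|a(0)\|_2,\qquad\Big\|\int\kappa a\Big\|_4\le CR^3\|\kappa\|_{L^2}\sup|a|.$$
4. *If $f$ has range $R\ge1$ and $R+k+2<L/2$, then $\big|\mathbb E[f\mid X\setminus B_{R+k}]-\mathbb Ef\big|\le CR^3e^{-k}\sup|f|$.*
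5. *If $f$ has range $R+2$ and $\mathbb E[f\mid X\setminus B_R]=0$, then $f=\mathsf D^*(1_{B_R}\mathsf Du)$ for some $u$ of range $R+2$, which is odd if $f$ is. For free $x\in B_R$ we have $|\mathsf D_xu|\le4\sup|f|$, and $z\mathbb E\int_{B_R}\lambda_x|\mathsf D_xu|^2dx\le2\|f\|_2^2$.*
6. *If $S,T$ each have at most two points and diameter at most $K$, then*
$$\big|\rho_L(S\cup T)-1_{\operatorname{dist}(S,T)>2}\,\rho_L(S)\rho_L(T)\big|\le C_Kz^{|S|+|T|+1}e^{-\operatorname{dist}(S,T)/2}.$$

**Lemma 3.4.** *The following holds in $\mathbb R^3$, and in $\Lambda$ for $R\le L/10$.*

1. *Let $R\ge1$. A divergence-free $u\in H^1(B_R)$ has a divergence-free extension in $H^1_0(B_{2R})$ with norm at most $C\|u\|_{H^1(B_R)}$. Also, $u$ has a vector potential whose $H^2(B_R)$ norm is at most $CR^A\|u\|_{H^1(B_R)}$.*
2. *Let $S$ be a set of spheres contained in $B(x_0,R)$, whose gaps to all other spheres are at least $h\in(0,1]$. For each unit vector $e$ there is a divergence-free $U$, supported in $B(x_0,R+1)$, equal to $e$ on the spheres of $S$ and to $0$ on the others, with $\|U\|^2\le CR^A/h$.*
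3. *If $U$ is divergence-free and rigid in $\mathcal B_i$ and $\mathcal B_j$, and $h_{ij}\le1$, then $|(U(x_i)-U(x_j))\cdot(x_i-x_j)|\le Ch_{ij}^{1/2}\|U\|$.*

### 3.5 Limitations and possible generalizations

Our result concerns linear response, with the limits taken in the order stated. We do not prove that $\underline\eta=\overline\eta$ at fixed $z$, and we obtain no rate for the error $o(\phi^2)$. The numerical values in the introduction are quoted from the literature and are not part of the theorem.

Theorem 3.2 is not tied to second order, and should be useful for the higher coefficients. Finite shear rates require different methods, since the steady state is then no longer reversible.

## 4 Approximation of the Stokes operator by pair flows

### 4.1 The two-sphere problem

Let $\mathcal H$ be the space of vector fields on $\mathcal O$ with $\|w\|_{\mathcal H}^2=\int w\cdot\mu^{-1}w<\infty$.

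**Lemma 4.1.** *The function $d$ is bounded and $\beta<\infty$. For every $\varepsilon>0$ there are $g\in C_c^\infty(\mathcal O)$ and a smooth divergence-free field $w$, which vanishes near $\partial\mathcal O$ and equals $Er$ for large $|r|$, such that*
$$\|w-Er-v^E+\mu\nabla g\|_{\mathcal H}^2\le\varepsilon,\qquad\int\big(2v^E\cdot\nabla g-\nabla g\cdot\mu\nabla g\big)\ge\beta-\varepsilon. \tag{4.1}$$
*Moreover $g(-r)=g(r)=-g(\sigma r)$, $w(-r)=-w(r)$ and $w(\sigma r)=-\sigma w(r)$.*

*Proof.* Write $r=t\hat r$ with $t=|r|$. The matrix $\mu$ has an eigenvalue $\mu_\parallel$ in the direction $\hat r$ and a double eigenvalue $\mu_\perp$. Both are bounded, by the Sobolev inequality. By Lemma 3.4(2) and (3), $\mu_\parallel\asymp\min(1,t-2)$. Testing with rigid rotations of the pair for $t\le6$, and with separate translations for $t\ge6$, gives $\mu_\perp\ge c$.

For a function $\alpha(t)$ put
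$$w_\alpha=\frac{\alpha}{t^2}(\hat r\cdot E\hat r)\hat r+\frac{\alpha'}{3t}\big(E\hat r-(\hat r\cdot E\hat r)\hat r\big).$$
As $E$ ranges over the traceless symmetric matrices, these are exactly the divergence-free fields that depend linearly and $O(3)$-equivariantly on $E$. Indeed, such a field is a combination of the two displayed vectors with radial coefficients, and zero divergence is the displayed relation between the coefficients. We have $w_{t^3}=Er$ and
$$\|w_\alpha\|_{\mathcal H}^2\asymp\int_2^\infty\Big(\frac{\alpha^2}{t^2\min(1,t-2)}+\alpha'^2\Big)dt. \tag{4.2}$$

Let $w_0=w_{\alpha_0}$, where $\alpha_0$ is smooth, vanishes for $t\le3$ and equals $t^3$ for $t\ge4$. We claim that $y=Er+v^E-w_0$ lies in $\mathcal H$. If $u$ is admissible and $v(u)=w_0-Er$, then $y\cdot\mu^{-1}y\le\|u-u_{r,0}\|^2$. For $t\le6$ there is such a $u$ of bounded norm; for $t\le3$, extend $-Ex$ from $B_3$.

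For $t\ge6$, let $\bar u=u^0(\cdot-r/2)+u^0(\cdot+r/2)$. Since $|u^0|+|\nabla u^0|\le C|x|^{-2}$, Lemma 3.4(1) gives an admissible $u$ with $v(u)=0$ and $\|u-\bar u\|\le Ct^{-2}$. By (2.4), $\bar u$ is orthogonal to the fields that are rigid in both spheres, and so is $u_{r,0}$. Hence $\|u-u_{r,0}\|\le\|u-\bar u\|$. This proves the claim, and also shows that $d$ is bounded.

Decompose $y=y_1+y_2$, where $y_1$ is the projection of $y$ onto the closure of $\{\mu\nabla g:g\in C_c^\infty(\mathcal O)\}$. Since $Er-w_0$ is divergence-free, the integral in (2.6) equals $\|y_1\|_{\mathcal H}^2-\|y_1-\mu\nabla g\|_{\mathcal H}^2$. Thus $\beta=\|y_1\|_{\mathcal H}^2$. We choose $g$ with $\mu\nabla g$ close to $y_1$, and symmetrize it.

The field $y_2$ is divergence-free and equivariant, so $y_2=w_\alpha$. Finiteness of (4.2) forces $\alpha(2)=0$. Cutting off near $2$ and near infinity and mollifying, we approximate $\alpha$ in the norm (4.2) by some $\tilde\alpha\in C_c^\infty(2,\infty)$. Then $w=w_0+w_{\tilde\alpha}$ has the required properties. ∎

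For the rest of this section we fix $\varepsilon$, $g$ and $w$. We choose $\delta\in(0,1)$ such that $w=0$ for $|r|\le2+\delta$, and any $K\ge30$ such that $g=0$ and $w=Er$ for $|r|\ge K$. Constants $C'$, and the required smallness of $z$, may depend on these choices. We put
$$G^*=\sum_{i<j}g(x_i-x_j),\qquad u_r=u_{r,\nabla g(r)}.$$
Let $\tilde u_r$ be the field $u_{r,F}$ for which $v(u_{r,F})=w(r)-Er$. By (4.1),
$$\int_{\mathcal O}\|\tilde u_r-u_r\|^2dr\le\varepsilon. \tag{4.3}$$

### 4.2 The superposition

Let $2<|r|<K$. The Euler–Lagrange equation for $u_r$ shows that every admissible $u$ satisfies
$$\langle u_r,u\rangle=c(r)-\nabla g(r)\cdot v(u),\qquad c(r):=\|u_r\|^2+\nabla g(r)\cdot v(u_r). \tag{4.4}$$
It also shows that $\langle u_r,\psi\rangle=0$ if $\psi$ equals the same constant in both spheres. By Lemma 3.4(1) and the Poincaré inequality, we can therefore write $\langle u_r,\psi\rangle=\int T_r:\nabla\psi$, where $T_r$ is supported in $B_K$ and $\|T_r\|_{L^2}\le C'$.

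Define $W_x,W_{x,y}\in H$ by requiring, for all $U\in H$,
$$\langle W_x,U\rangle=-5\int_{B(x,1)}E:\nabla U,\qquad\langle W_x+W_y+W_{x,y},U\rangle=\int T_{x-y}\big(\cdot-\tfrac{x+y}2\big):\nabla U.$$
We set $W_{x,y}=0$ unless $2<|x-y|<K$. The standard bounds for the periodic Stokeslet give
$$\|W_x\|_{H^1(B)}\le C(1+|x|)^{-2},\qquad\|W_{x,y}\|_{H^1(B)}\le C'(1+|x|)^{-2}. \tag{4.5}$$
As $L\to\infty$, the fields $W_x$ and $W_x+W_y+W_{x,y}$ converge in $H^1_{\rm loc}$ to the corresponding translates of $u^0$ and $u_{x-y}$, uniformly in $x-y$. Their scalar products converge as well.

Our approximation is
$$W=W(X)=W^{I}+W^{II},\qquad W^I=\sum_iW_{x_i},\qquad W^{II}=\sum_{i<j}W_{x_i,x_j}.$$
By (2.4) and (4.4), every $U\in\mathcal A$ satisfies
$$\|U\|^2=\|U-W\|^2+\mathcal D_W-2V(U)\cdot\nabla G^*, \tag{4.6}$$
where
$$\mathcal D_W=2Nd_0+2\sum_{i<j,\ |x_i-x_j|<K}\big(c(x_i-x_j)-2d_0\big)-\|W\|^2.$$

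**Proposition 4.2.** *With $b^*=b_H(K)+\frac1{2|B|^2}\int(2v^E\cdot\nabla g-\nabla g\cdot\mu\nabla g)$, we have*
$$\limsup_{L\to\infty}\big|L^{-3}\mathbb E\mathcal D_W-\tfrac52\phi-b^*\phi^2\big|\le C'z^3.$$

*Proof.* The fields $\mathbb EW^I$ and $\mathbb EW^{II}$ are constant in space and have zero mean, so they vanish. Expand $\mathbb E\|W\|^2$ as a double sum over singletons and pairs $S,T$. In the terms with disjoint $S$ and $T$ we may thus replace $\rho_L(S\cup T)$ by $\rho_L(S\cup T)-\rho_L(S)\rho_L(T)$.

All scalar products are bounded by $C'$. By Lemma 3.3(1) and (6), the terms with three or four particles contribute $O(z^3)$ per unit volume. Up to $C'z^3$, we are left with
$$L^{-3}\mathbb E\|W\|^2=\rho_L\|W_0\|^2-\rho_L^2\int_{B_2}\langle W_0,W_r\rangle\,dr+\frac{\rho_L^2}2\int_{2<|r|<K}\big(2\langle W_0+W_r,W_{0,r}\rangle+\|W_{0,r}\|^2\big)dr.$$
As $L\to\infty$, the right-hand side converges to
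$$\rho d_0+\frac{\rho^2}2\int_{2<|r|<K}\big(\|u_r\|^2-2d_0\big)dr-\rho^2\int_{B_K}\langle u^0,u^0(\cdot-r)\rangle\,dr.$$

By (2.4), the Fourier transform of $r\mapsto\langle u^0,u^0(\cdot-r)\rangle$ is $25\,|\widehat{1_B}(k)|^2\,(|E\hat k|^2-(\hat k\cdot E\hat k)^2)$. The last factor has angular mean $1/10$. Hence the integral over $B_K$ equals $\frac52\int_{B_K}1_B*1_B=\frac52|B|^2$.

The claim follows, since $2c(r)-\|u_r\|^2=d+2v^E\cdot\nabla g-\nabla g\cdot\mu\nabla g$. ∎

### 4.3 An admissible flow with small Itô–Stratonovich correction

**Proposition 4.3.** *There is a measurable choice of $U\in\mathcal A$ such that $V=V(U)$ is locally Lipschitz on $\Omega$ and, for every $s>0$,*
$$\limsup_{L\to\infty}L^{-3}\mathbb E\|U-W\|^2\le C(\varepsilon+K^{-1})z^2+C'z^{5/2}, \tag{4.7}$$
$$\limsup_{L\to\infty}L^{-3}\big(|\mathbb E[V\cdot\nabla G^*]|+\|\operatorname{div}V\|_2^2\big)\le C'z^3, \tag{4.8}$$
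$$\limsup_{L\to\infty}L^{-3}\|\operatorname{div}V\|_{-1,s}^2\le C'z^{12/5}. \tag{4.9}$$

*Proof.* We call *clusters* the connected components for the relation $|x_i-x_j|<K$, and *$t$-groups* those for the relation $h_{ij}<t$. Counting spanning trees and using $\rho_L(S)\le z^{|S|}$, we get
$$\mathbb P(\text{a cluster of at least }m\text{ particles has a center in }B)\le(C'z)^m. \tag{4.10}$$
Call $X$ *regular* if all its clusters have at most $\ell$ particles. Irregular configurations have negligible probability.

*Step 1: the velocities.* As in [DG23b], we let nearly touching spheres move together. Let $t_*$ be the largest $t\le2$ for which all $t$-groups have at most $\ell$ particles. It is a positive Lipschitz function on $\Omega$, equal to $2$ on regular configurations. Counting trees again gives $\mathbb P(t_*<t)\le L^3(Czt)^\ell$. Hence each moment of $1/t_*$ is bounded for large $L$.

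For $t\le t_*$, let $\bar x_i^t$ be the barycenter of the $t$-group of $i$. Let $\vartheta(r)$ be the length of $\{t\in[1,2]:t>|r|-2\}$, and put $\tilde w=w-(1-\vartheta)Er$. This field is odd and Lipschitz, and it is supported in $\{2+\delta\le|r|\le K\}$. Take a smooth $\chi$ with $\chi=0$ on $[0,4]$ and $\chi=1$ on $[5,\infty)$, and define
$$V_i=-\frac2{t_*}\int_{t_*/2}^{t_*}E(x_i-\bar x_i^t)\,dt+\frac12\sum_{j\ne i}\tilde w(x_i-x_j)\prod_{k\ne i,j}\chi(|x_k-x_i|)\,\chi(|x_k-x_j|).$$

Moving the particles by $\epsilon$ changes the $t$-groups only if $t$ is within $2\epsilon$ of one of the gaps. Thus $V$ is locally Lipschitz, with $|V|+|\operatorname{div}V|\le C'L^A/t_*$. The second sum vanishes whenever particle $i$ has a gap smaller than $\delta$. Therefore
$$V_i-V_j+E(x_i-x_j)=0\qquad\text{if }h_{ij}<\min(\delta,t_*/2). \tag{4.11}$$

On regular configurations, $V_i$ depends only on the cluster $\mathcal C$ of $i$. On a cluster of $m$ particles, the velocities and their derivatives are bounded by $C'm^A$. If $m=1$, then $V_i=0$. If $\mathcal C=\{i,j\}$, then $V_i=-V_j=\frac12(w(r)-Er)$ with $r=x_i-x_j$. Consequently
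$$\gamma(\mathcal C):=\sum_{i\in\mathcal C}\operatorname{div}_{x_i}V_i=0\qquad\text{for }m\le2.$$

*Step 2: proof of (4.8) and (4.9).* Up to an error that is negligible in $L^2$, we have $\operatorname{div}V=\sum_{3\le m\le\ell}f_m^\Lambda$, where
$$f_m=\frac1{m|B|}\sum_{|\mathcal C|=m}\gamma(\mathcal C)\,\#(\mathcal C\cap B).$$
Here $\gamma$ is computed with $t_*=2$, and set to zero where it is undefined. The function $f_m$ is odd, because $\sigma E\sigma=-E$. It has range $K(m+1)$, is bounded by $C'm^A$, and is nonzero with probability at most $(C'z)^m$.

Lemma 3.3(3) gives $\|f_m^\Lambda\|_2\le C'L^{3/2}m^A(C'z)^{m/2}$, and hence the bound on $\|\operatorname{div}V\|_2$. For (4.9), apply Theorem 3.2 to the terms with $m\le m_0$, and use the $L^2$ bound for the others. Letting $L\to\infty$ and then $m_0\to\infty$, we obtain
$$\limsup_{L\to\infty}L^{-3/2}\|\operatorname{div}V\|_{-1,s}\le C'\sum_{m\ge3}m^A(C'z)^{2m/5}\le C'z^{6/5}.$$

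Clusters of two particles with separation $r$ have intensity $\frac12z^2+O(z^3)$. They contribute $\frac12z^2\int(w-Er)\cdot\nabla g+O(z^3)$ to $L^{-3}\mathbb E[V\cdot\nabla G^*]$, and this integral vanishes. Larger clusters contribute $O(z^3)$ by (4.10). This proves (4.8).

*Step 3: moments of $W$.* By (4.5) and Lemma 3.3(2),
$$\mathbb E\|W^I\|_{H^1(B)}^2\le Cz,\qquad\mathbb E\|W^{II}\|_{H^1(B)}^2\le C'z^2, \tag{4.12}$$
and each moment of $\|W\|_{H^1(B)}$ is bounded uniformly in $L$.

On the event $X\cap B_K=\emptyset$, we have $W^I=\sum_{|x_i|\ge K}W_{x_i}$. In $H^1(B)$, this sum has variance at most $Cz\int_{|x|\ge K}|x|^{-4}dx$. Its mean is $-\rho_L\int_{B_K}W_x\,dx$, which is bounded by $C'z$. Hence
$$\mathbb E\big[1_{X\cap B_K=\emptyset}\|W\|_{H^1(B)}^2\big]\le Cz/K+C'z^2. \tag{4.13}$$

*Step 4: the fluid velocity.* For regular $X$ we set $U=W+\sum_{\mathcal C}U_{\mathcal C}$. Each $U_{\mathcal C}$ will be divergence-free and supported within distance $11$ of $\mathcal C$. These corrections thus have zero mean and disjoint supports. Note that $W(X)=W(\mathcal C)+W(X\setminus\mathcal C)$.

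If $\mathcal C=\{i\}$, we extend $u^0(\cdot-x_i)-W$ from $\mathcal B_i$ by Lemma 3.4(1). Then
$$\|U_{\mathcal C}\|^2\le C\|W(X-x_i)\|_{H^1(\mathcal B_i)}^2+o(1)\qquad\text{as }L\to\infty.$$
By Lemma 3.3(1) and (4.13), singletons contribute at most $Cz^2/K+C'z^3$ to (4.7).

If $\mathcal C$ is a pair with midpoint $\bar x$ and separation $r$, we extend $\tilde u_r(\cdot-\bar x)-W$. We do so from $O=B(\bar x,4)$ if $|r|\le6$, and from the union $O$ of the two spheres otherwise. By the Sobolev inequality in $\mathbb R^3$,
$$\|U_{\mathcal C}\|^2\le C\|\tilde u_r-u_r\|^2+C\|W(X\setminus\mathcal C)\|_{H^1(O)}^2+o(1).$$
By (4.3) and (4.12), pairs contribute at most $C\varepsilon z^2+C'z^3$.

Let $\mathcal C$ have $m\ge3$ particles, and let $S\subset\mathcal C$ be a $\delta$-group. By (4.11), the affine field $T_S=V_i-E(x-x_i)$ does not depend on $i\in S$. Let $Y_S$ be a vector potential of $T_S-W$ on a ball $O$ of radius $2Km$ containing the spheres of $\mathcal C$. Let $\theta_S$ be a cutoff equal to $1$ near the spheres of $S$, supported within distance $\delta/3$ of them, with $|\nabla^k\theta_S|\le C\delta^{-k}$ for $k\le2$. We put $U_{\mathcal C}=\sum_S\operatorname{curl}(\theta_SY_S)$. Then
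$$\|U_{\mathcal C}\|^2\le C'm^A\big(1+\|W\|_{H^1(O)}^2\big).$$
By Hölder's inequality, (4.10) and Step 3, these clusters contribute at most $C'\sum_{m\ge3}m^A(C'z)^{5m/6}\le C'z^{5/2}$.

For irregular $X$ we put $U=\sum_S\operatorname{curl}(\theta_SY_S)$. Now $S$ runs over all $\min(\delta,t_*/2)$-groups, $\theta_S$ is adapted to this threshold, and $Y_S$ is a potential of $T_S$. Then $\|U-W\|^2\le C'L^At_*^{-4}$, so this event has a negligible contribution. In all cases $U\in\mathcal A$ and $V(U)=V$. ∎

## 5 Estimates for the resolvent

This section does not use Section 4. Throughout, $G\in C_b^1(\Omega)$ and $\psi(x)=G(X+x)$ for free $x$.

### 5.1 Moving one particle

We say that a particle is *$b$-connected* to a set if it is joined to that set by a chain of particles with steps shorter than $b$. For free $x,y$, let $T$ be the set of particles of $X$ that are $60$-connected to the segment $[x,y]$. Put $j=1+\lceil|x-y|\rceil+\#T$, and let $h$ be the minimum of $1$ and of all gaps in $T+x$ and in $T+y$.

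**Lemma 5.1.** *There is a universal $C_1$ such that, with*
$$\omega(x,y)=C_1^{\,j}\log(e/h),\qquad\Theta(x)^2=\int1_{j\le\sqrt L}\,\lambda_x\lambda_y\frac{(\psi(x)-\psi(y))^2}{\omega(x,y)}\,dy,$$
*we have $z\,\mathbb E\int_\Lambda\Theta^2\le\mathcal E(G)$.*

*Proof.* Let $\mathsf e_R(x)$ be the maximum in (2.1), with $F=\nabla G$, over the fields supported in $B(x,R)$, and let $U_x$ be the maximizer. Then $\mathsf e_R(x)=\|U_x\|^2=V(U_x)\cdot\nabla G$. Testing (2.1) with $|B_R|^{-1}\int U_x\,dx$ gives $\int\mathsf e_R\le|B_R|\,\nabla G\cdot M\nabla G$. Since the centers are separated, it follows that
$$\mathbb E\sum_i\mathsf e_R(x_i)\le CR^3\mathcal E(G). \tag{5.1}$$

Fix $j\le\sqrt L$ and $r=y-x$, and choose a unit vector $\nu\perp r$ depending only on $r$. Let $S$ be the set of particles $u\in X$ that are $20$-connected to $[x,y]$ and satisfy $(u-x)\cdot\nu>0$. We join $X+x$ to $X+y$ in three stages.

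1. For $0\le t\le4$, move the extra particle to $x+t\nu$ and translate $S$ by $2t\nu$.
2. Move the extra particle from $x+4\nu$ to $y+4\nu$ along a straight line.
3. Reverse the first stage, with $y$ in place of $x$.

Consider the first stage. There are three rigid parts: the extra particle, $S$, and the rest. Let $\gamma(t)$ be the minimum of $1$ and of the gaps between different parts.

Particles that are not $20$-connected to the segment remain at distance at least $12$ from the moving ones. For all other pairs in different parts, the relative position $q$ can be oriented so that $q\cdot\nu\ge0$, and it becomes $q+t\nu$ or $q+2t\nu$. Hence its squared length increases by at least $t^2$. The path therefore stays in $\Omega$, and
$$\gamma(t)\ge c\,(h+t^2). \tag{5.2}$$

By Lemma 3.4(2), the velocity along the path is $V(U)$ for some $U\in\mathcal A_0$ with $\|U\|^2\le Cj^A/\gamma$, supported within distance $Cj$ of the extra particle. Thus $|\frac d{dt}G|^2\le Cj^A\gamma^{-1}\mathsf e_{Cj}$, where $\mathsf e_{Cj}$ is centered at that particle. By the Cauchy–Schwarz inequality and (5.2), the squared increment of $G$ is at most
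$$Cj^A\int_0^4\gamma^{-1/2}dt\int_0^4\gamma^{-1/2}\mathsf e_{Cj}\,dt\le Cj^A\log(e/h)\int_0^4\gamma^{-1/2}\mathsf e_{Cj}\,dt. \tag{5.3}$$

We divide by the logarithm and integrate with respect to $z\lambda_x\,dx\,d\mathbb P$. By Lemma 3.3(1), this amounts to taking an expectation and summing over the label $i$ of the extra particle. For fixed $i$, $t$ and labels of $S$, the map to the current configuration $X'$ is a translation, so it preserves the measure.

We now count preimages. In $X'$, the particles of $S$ are among those that are $40$-connected to $[x_i',x_i'+r]$. Conversely, all such particles other than $i$ belong to $T$, because no particle has moved by more than $8$. Given $X'$, $i$ and $r$, there are thus at most $2^j$ choices of $S$. Each choice determines $\gamma$, and (5.2) restricts $t$ to an interval of length $C\sqrt\gamma$. This cancels the factor $\gamma^{-1/2}$ in (5.3). By (5.1), the first stage contributes at most $Cj^A2^j\mathcal E(G)$.

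The third stage is symmetric. In the second stage, the extra particle stays at distance at least $4$ from all other centers. The same change of variables then gives the same bound, without singular factors. Finally, we integrate over $|r|\le j$, divide by $C_1^j$ and sum over $j$. ∎

### 5.2 Replacing insertions by transport

**Lemma 5.2.** *Let $z\le z_0$, and let $a$ be a bounded field of range $R\ge1$, with mean zero, which vanishes where $\lambda_x=0$. Then, for every $s>0$,*
$$\limsup_{L\to\infty}L^{-3/2}\|\mathsf D^*a\|_{-1,s}\le C\sqrt z\,R^A\big(\sup|a|\big)^{1/5}\limsup_{L\to\infty}\|a(0)\|_2^{4/5}.$$

*Proof.* *Step 1: a random length.* Let $r_x$ be the smallest positive integer such that the free part of $B(x,r_x)$ has volume at least $1$. Put $R_x=r_x+2$ and $O_x=B(x,R_x)$.

If $r_x>k$, then $B(x,k+2)$ contains at least $ck^3$ particles. By Poisson domination, $\mathbb P(r_x>k)\le(Cz)^{ck^3}$. Let $m_k$ be the number of particles that are $60$-connected to $B(x,k)$. Comparison with a subcritical branching process gives $\mathbb E\,b^{m_k}\le\exp(C_bzk^3)$ for any $b>1$, provided $z$ is small in terms of $b$. Finally, the probability that some gap within distance $k$ of a given point is below $t$ is at most $Ck^3t$, also after the insertion of a particle at a given free point.

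Let $\mathcal R$ be the event that at least half of $\Lambda$ is free and that, for every $x$, both $R_x$ and the number of particles $60$-connected to $O_x$ are at most $\ell$. Its complement is an increasing event of negligible probability. Put
$$Z_x=1_{\mathcal R}\,e^{R_x}\Big(\int_{O_x}\lambda_x\lambda_y\,\omega(x,y)\,dy+\iint_{O_x\times O_x}\lambda_y\lambda_{y'}\,\omega(y,y')\,dy\,dy'\Big)^{1/2}.$$
Decomposing according to $R_x$, and using the three bounds above with Hölder's inequality, we get $\|Z_x\|_{20}\le C$ for $z\le z_0$.

*Step 2: removing the spatial mean.* Let $\bar a$ and $\bar\lambda$ be the averages over $\Lambda$. Set
$$\zeta=\bar a/\max(\bar\lambda,\tfrac12),\qquad a'=1_{\mathcal R}(a-\zeta\lambda),$$
so that $\int a'\,dx=0$. The function $\mathsf D^*a-\mathsf D^*a'-\mathsf D^*\zeta$ is $O(L^3)$ and vanishes on $\mathcal R$, so it is negligible in $L^2$. Moreover,
$$\mathsf D^*\zeta=\zeta\,(N-zL^3\bar\lambda)+\sum_i\big(\zeta(X-x_i)-\zeta(X)\big).$$

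With constants depending on $a$, we have $|\mathsf D_x\zeta|=O(L^{-3})$. Lemma 3.3(3) gives $\|\zeta\|_4=O(L^{-3/2})$, and Lemma 3.3(1) and (2) give $\|N-zL^3\bar\lambda\|_4=O(L^{3/2})$. Hence $\|\mathsf D^*\zeta\|_2=O(1)$. As $s$ is fixed, it suffices to estimate $\mathsf D^*a'$.

*Step 3: extension across the obstacles.* On $\mathcal R$, let $p_x$ be the uniform probability density on the free part of $B(x,r_x)$. Let $\theta$ be a smooth probability density supported in $B$, and put
$$q_x(y)=\int\theta(x-x')p_{x'}(y)\,dx',\qquad\bar\psi(x)=\int q_x(y)\psi(y)\,dy.$$
The density $q_x$ is supported in the free part of $O_x$. It satisfies $q_x\le1$, $|\nabla_xq_x|\le C$ and $\int\nabla_xq_x\,dy=0$. The Cauchy–Schwarz inequality therefore gives
$$\lambda_x|\psi(x)-\bar\psi(x)|\le Z_x\Theta(x),\qquad|\nabla\bar\psi(x)|\le CZ_x\Big(\int e^{-|x-y|}\Theta(y)^2dy\Big)^{1/2}.$$

Let $J=\nabla\Delta^{-1}a'$. Since $\int a'=0$, Lemma 3.3(1) yields
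$$\mathbb E[G\,\mathsf D^*a']=z\mathbb E\int a'\psi=z\mathbb E\int a'(\psi-\bar\psi)-z\mathbb E\int J\cdot\nabla\bar\psi.$$
By Hölder's inequality, stationarity and Lemma 5.1,
$$|\mathbb E[G\,\mathsf D^*a']|\le C\sqrt z\,L^{3/2}\big(\|a'(0)\|_{20/9}+\|J(0)\|_{20/9}\big)\,\mathcal E(G)^{1/2}. \tag{5.4}$$

The kernel of $\nabla\Delta^{-1}$ is bounded by $C|x|^{-2}$, so its $L^1$ norm is $O(L)$. The term $\zeta\lambda$ thus contributes $O(L^{-1/2})$ to the bracket in (5.4). For the term $a$, we use that the kernel is bounded in $L^1(B)$ and in $L^2(\Lambda\setminus B)$, uniformly in $L$. This is where dimension three enters. By Minkowski's inequality and Lemma 3.3(3),
$$\|\nabla\Delta^{-1}(a-\bar a)(0)\|_2\le CR^3\|a(0)\|_2,\qquad\|\nabla\Delta^{-1}(a-\bar a)(0)\|_4\le CR^3\sup|a|.$$
Interpolating with $\frac9{20}=\frac45\cdot\frac12+\frac15\cdot\frac14$ completes the proof. ∎

### 5.3 Proof of Theorem 3.2

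Put $f_{-1}=f$ and $f_k=\mathbb E[f\mid X\setminus B_{R+k}]$ for $k\ge0$. These functions are odd, have range $R+k+2$, and do not depend on $L$ once $L$ is large. Since $\mathbb Ef=0$, Lemma 3.3(4) shows that $g_k=f_{k-1}-f_k$ satisfies
$$\|g_k\|_2\le p^{1/2},\qquad\sup|g_k|\le CR^3e^{-k},\qquad\mathbb E[g_k\mid X\setminus B_{R+k}]=0.$$

Let $u_k$ be given by Lemma 3.3(5), and set $h_k(x,X)=1_{B_{R+k}}(x)\lambda_x\mathsf D_xu_k$. Then
$$g_k^\Lambda=\mathsf D^*a_k,\qquad a_k(x,X)=\int h_k(x-y,\tau_yX)\,dy.$$
The field $a_k$ has range $2(R+k)+2$. It has mean zero, because $u_k$ is odd. Moreover,
$$\sup|a_k|\le C(R+k)^6e^{-k},\qquad\|a_k(0)\|_2^2\le C(R+k)^3p/z.$$
Lemma 5.2 gives
$$\limsup_{L\to\infty}L^{-3/2}\|g_k^\Lambda\|_{-1,s}\le C(R+k)^Ae^{-k/5}p^{2/5}.$$

Finally, $f=\sum_{k\le k_0}g_k+f_{k_0}$. By Lemma 3.3(3) and (4),
$$L^{-3/2}\|f_{k_0}^\Lambda\|_{-1,s}\le Cs^{-1/2}(R+k_0)^6e^{-k_0}.$$
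We let $L\to\infty$ and then $k_0\to\infty$. ∎

## 6 Passage to the limit

*Proof of Theorem 3.1.* Take $G^*$, $W$, $U$ and $V$ from Section 4. For $G\in C_b^1(\Omega)$ define
$$\Phi(G)=\mathbb E\min_{U'\in\mathcal A}\Big(\|U'\|^2+2(V(U')-V)\cdot\nabla G\Big)-2\mathbb E[G\operatorname{div}V]-s\mathbb EG^2.$$
If $G$ has compact support, then $\mathbb E[V\cdot\nabla G]=-\mathbb E[G\operatorname{div}V]$. By (2.2) and (3.1), therefore,
$$L^3(\eta_L(s)-1)=\sup_{G\in C_c^\infty(\Omega)}\Phi(G).$$

We first check that $G^*$ may be used as a test function. Since $U^E-U\in\mathcal A_0$ and $\|U^E-U\|\le\|U\|$, we have
$$|(V^E-V)\cdot F|\le\|U\|(F\cdot MF)^{1/2}.$$
Thus $\Phi$ is continuous for the norm $(\mathcal E(G)+s\mathbb EG^2)^{1/2}$.

By Lemma 3.4(3), $\nabla h_{ij}\cdot M\nabla h_{ij}\le Ch_{ij}$ for $h_{ij}\le1$. A logarithmic cutoff of $h_{ij}$ between $t^2$ and $t$ hence has energy $O(1/|\log t|)$, for fixed $L$. Multiplying $G^*$ by these cutoffs, we approximate it in the above norm by elements of $C_c^\infty(\Omega)$. So the supremum is at least $\Phi(G^*)$.

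Now write $G=G^*+G'$ and put $\mathcal I=\mathbb E[\mathcal D_W-2V\cdot\nabla G^*]$. By (4.6),
$$\Phi(G)=\mathcal I+\mathbb E\min_{U'\in\mathcal A}\Big(\|U'-W\|^2+2(V(U')-V)\cdot\nabla G'\Big)-2\mathbb E[G\operatorname{div}V]-s\mathbb EG^2.$$
For $G'=0$ the minimum is nonnegative, which gives a lower bound.

For the upper bound, insert $U'=U+U''$ with $U''\in\mathcal A_0$. By (2.1), the minimum is at most
$$2\|U-W\|^2-\tfrac12\nabla G'\cdot M\nabla G'.$$
We also use $-G^2\le(G^*)^2-\frac12(G')^2$ and
$$-2\mathbb E[G'\operatorname{div}V]-\tfrac12\big(\mathcal E(G')+s\mathbb E(G')^2\big)\le2\|\operatorname{div}V\|_{-1,s}^2.$$
Together, the two bounds yield
$$\big|L^3(\eta_L(s)-1)-\mathcal I\big|\le2\mathbb E\|U-W\|^2+2\|\operatorname{div}V\|_{-1,s}^2+2\|G^*\|_2\|\operatorname{div}V\|_2+s\|G^*\|_2^2.$$

The function $G^*$ has the form $f^\Lambda$, with $f$ odd, bounded, of finite range, and nonzero with probability at most $C'z^2$. Hence $\|G^*\|_2\le C'zL^{3/2}$. We apply Propositions 4.2 and 4.3, let $L\to\infty$, and then let $s\to0$. For $\eta\in\{\underline\eta,\overline\eta\}$ and small $z$, we find
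$$\big|\eta-1-\tfrac52\phi-b^*\phi^2\big|\le C(\varepsilon+K^{-1})z^2+C'z^{12/5}.$$
In particular, $\overline\eta<\infty$.

By (4.1), $|b^*-b_H(K)-b_B|\le C\varepsilon$. Thus, for every $\varepsilon>0$ and all sufficiently large $K$,
$$\limsup_{z\to0}\Big|\frac{\eta-1-\frac52\phi}{\phi^2}-b_H(K)-b_B\Big|\le C(\varepsilon+K^{-1}).$$
Since $\eta$ does not depend on $K$, this shows that $b_H(K)$ is Cauchy as $K\to\infty$. Letting $K\to\infty$ and $\varepsilon\to0$ proves the expansion. ∎

## A Proof of Lemma 3.3

The identity and the bound on correlations in (1) follow directly from the definition of $\mathbb P$. For the domination, see [GK97].

For the other items we use the birth-and-death dynamics, following [BCC02, Wu04]. Fix a region $O$, either a ball or $\Lambda$, and freeze the particles outside $O$. Particles in $O$ die at rate $1$ and are born with intensity $z\lambda_x$. The generator is $-\mathsf D^*(1_O\mathsf D\,\cdot)$, and the conditional law of $\mathbb P$ is reversible.

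Couple two copies by using the same births and deaths whenever possible. A discrepancy then disappears at rate $1$, and creates new ones within distance $2$ at rate at most $z|B_2|$. Assume $2e^2z|B_2|\le1$. The semigroup then satisfies
$$\sup|\mathsf DP_tf|\le e^{-t/2}\sup|\mathsf Df|,$$
so the spectral gap is at least $1/2$. This gives the Poincaré inequality in (2), and gives (5) with $u=\int_0^\infty P_tf\,dt$. The moment bound in (2) follows by applying the Poincaré inequality to $(f-\mathbb Ef)^{2^k}$, inductively in $k$.

For (3), note that $\mathsf D_y\int\kappa a$ involves only $x\in B(y,R)$. The $L^4$ bound is then immediate from (2). The $L^2$ bound follows from the Poincaré inequality together with
$$z\,\mathbb E\int_{B(x,R)}\lambda_y\,a(x,X+y)^2dy=\mathbb E\big[\#(X\cap B(x,R))\,a(x,X)^2\big]\le CR^3\|a(0)\|_2^2.$$

For (4), couple two copies in $O=B_{R+k}$ with different exterior configurations and empty initial state. The intensity $n_t(x)$ of discrepancies satisfies
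$$\partial_tn\le-n+z\int_{B(x,2)\cap O}n+z1_{\operatorname{dist}(x,\partial O)\le2}.$$
Hence $n_t(x)\le Cze^{-\operatorname{dist}(x,\partial O)}$. We let $t\to\infty$ and integrate over $B_R$. In particular, $\rho_L=z\mathbb E\lambda_0=z+O(z^2)$ converges as $L\to\infty$.

For (6), let $\lambda_S$ be the indicator of $X+S\in\Omega$. Then $\rho_L(S)=z^{|S|}\mathbb E\lambda_S$ and
$$\rho_L(S\cup T)=z^{|S|+|T|}\,1_{\operatorname{dist}(S,T)>2}\,\mathbb E[\lambda_S\lambda_T].$$
If the points of $T$ do not overlap, then $\mathbb P(\lambda_T=0)\le Cz$. So (4) gives $|\operatorname{Cov}(\lambda_S,\lambda_T)|\le C_Kze^{-\operatorname{dist}(S,T)/2}$. ∎

## B Proof of Lemma 3.4

(1) Extend $u$ in $H^1$, cut off, and correct the divergence in $B_{2R}\setminus B_R$ by the Bogovskiĭ operator [Gal11]. This is possible because $u$ has zero flux through $\partial B_R$. If $\tilde u$ is the extension, then $\operatorname{curl}(-\Delta)^{-1}\tilde u$ is a potential with the stated bound.

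(2) Let $d_1$ be the distance to the spheres of $S$. Let $d_2$ be the distance to the union of the other spheres and the complement of $B(x_0,R+1)$, and put $\mathsf d=\min(1,d_1+d_2)$. Using regularized distances, we find a cutoff $\theta$ equal to $1$ near $\{d_1=0\}$ and to $0$ near $\{d_2=0\}$. It satisfies $|\nabla^k\theta|\le C\mathsf d^{-k}$ for $k=1,2$, and $\mathsf d\ge ch$.

For $i\in S$ and $j\notin S$ with $h_{ij}$ below a small constant, let $c_{ij}$ be the midpoint of $x_i$ and $x_j$. These midpoints are at mutual distance at least $1$. A point at which $\mathsf d\le t$, with $t$ small, lies in a lens of thickness $Ct$ and radius $C\sqrt t$ around some $c_{ij}$. Hence $|\{\mathsf d\le t\}|\le CR^3t^2$, and $\int_{B(x_0,R+1)}\mathsf d^{-3}\le CR^3/h$.

Let $Y_0=\frac12e\times(x-x_0)$. With a cutoff $\chi$ equal to $1$ near $0$ and supported in $B_{1/2}$, put
$$Y=Y_0-\sum_{i,j}\nabla\big(\chi(x-c_{ij})\,Y_0(c_{ij})\cdot(x-c_{ij})\big).$$
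Then $\operatorname{curl}Y=e$, $Y(c_{ij})=0$ and $|\nabla Y|+|\nabla^2Y|\le CR$. It follows that $|Y|\le CR\sqrt{\mathsf d}$ in $B(x_0,R+1)$. The field $U=\operatorname{curl}(\theta Y)$ has the required values and satisfies $|\nabla U|\le CR\,\mathsf d^{-3/2}$, which gives the energy bound.

(3) This is the inequality of [Sta04], and we recall its proof. We may assume that $h=h_{ij}$ is small. Subtract the rigid motion of $\mathcal B_j$; its gradient is bounded by $C\|U\|$, and the normal relative velocity $v_n$ is unchanged.

Let $Q_t$ be the part of the gap within distance $t\le\sqrt h$ of the line of centers. The flux through its lateral boundary has absolute value $\pi t^2|v_n|$. Integrating in $t$ and using the Poincaré inequality across the gap, we get
$$h^{3/2}|v_n|\le C\int_{Q_{\sqrt h}}|U|\le C|Q_{\sqrt h}|^{1/2}\,h\,\|U\|\le Ch^2\|U\|.\qquad∎$$

## References

- [Bat77] G. K. Batchelor, The effect of Brownian motion on the bulk stress in a suspension of spherical particles, *J. Fluid Mech.* 83 (1977).
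- [BG72] G. K. Batchelor, J. T. Green, The determination of the bulk stress in a suspension of spherical particles to order $c^2$, *J. Fluid Mech.* 56 (1972).
- [BCC02] L. Bertini, N. Cancrini, F. Cesi, The spectral gap for a Glauber-type dynamics in a continuous gas, *Ann. Inst. H. Poincaré Probab. Statist.* 38 (2002).
- [Bra93] J. F. Brady, The rheological behavior of concentrated colloidal dispersions, *J. Chem. Phys.* 99 (1993).
- [CF88] B. Cichocki, B. U. Felderhof, Long-time self-diffusion coefficient and zero-frequency viscosity of dilute suspensions of spherical Brownian particles, *J. Chem. Phys.* 89 (1988).
- [Due24] M. Duerinckx, Semi-dilute rheology of particle suspensions: derivation of Doi-type models, *Arch. Ration. Mech. Anal.* 248 (2024).
- [DG23a] M. Duerinckx, A. Gloria, *On Einstein's effective viscosity formula*, Mem. Eur. Math. Soc. (2023).
- [DG23b] M. Duerinckx, A. Gloria, Continuum percolation in stochastic homogenization and the effective viscosity problem, *Arch. Ration. Mech. Anal.* 247 (2023).
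- [DG26] M. Duerinckx, A. Gloria, Batchelor's formula and infrared renormalization for sedimentation, arXiv:2607.09995.
- [EMY94] R. Esposito, R. Marra, H.-T. Yau, Diffusive limit of asymmetric simple exclusion, *Rev. Math. Phys.* 6 (1994).
- [Gal11] G. P. Galdi, *An introduction to the mathematical theory of the Navier–Stokes equations*, 2nd ed., Springer, 2011.
- [GK97] H.-O. Georgii, T. Küneth, Stochastic comparison of point random fields, *J. Appl. Probab.* 34 (1997).
- [Ger21] D. Gérard-Varet, Derivation of the Batchelor–Green formula for random suspensions, *J. Math. Pures Appl.* 152 (2021).
- [GH20] D. Gérard-Varet, M. Hillairet, Analysis of the viscosity of dilute suspensions beyond Einstein's formula, *Arch. Ration. Mech. Anal.* 238 (2020).
- [GH21] D. Gérard-Varet, R. M. Höfer, Mild assumptions for the derivation of Einstein's effective viscosity formula, *Comm. Partial Differential Equations* 46 (2021).
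- [GM22] D. Gérard-Varet, A. Mecherbet, On the correction to Einstein's formula for the effective viscosity, *Ann. Inst. H. Poincaré C* 39 (2022).
- [HW20] M. Hillairet, D. Wu, Effective viscosity of a polydispersed suspension, *J. Math. Pures Appl.* 138 (2020).
- [HLM22] R. M. Höfer, M. Leocata, A. Mecherbet, Derivation of the viscoelastic stress in Stokes flows induced by non-spherical Brownian rigid particles through homogenization, arXiv preprint, February 2022.
- [KK91] S. Kim, S. J. Karrila, *Microhydrodynamics*, Butterworth–Heinemann, 1991.
- [NB98] G. Nägele, J. Bergenholtz, Linear viscoelasticity of colloidal mixtures, *J. Chem. Phys.* 108 (1998).
- [NS20] B. Niethammer, R. Schubert, A local version of Einstein's formula for the effective viscosity of suspensions, *SIAM J. Math. Anal.* 52 (2020).
- [OLX26] J. Olszewski, Z. Liu, J. Xu, Three-body corrections to the Brownian viscosity of hard spheres without hydrodynamic interactions, arXiv:2610.24948.
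- [PS47] W. Prager, J. L. Synge, Approximations in elasticity based on the concept of function space, *Quart. Appl. Math.* 5 (1947).
- [Qua92] J. Quastel, Diffusion of color in the simple exclusion process, *Comm. Pure Appl. Math.* 45 (1992).
- [Sta04] V. N. Starovoitov, Behavior of a rigid body in an incompressible viscous fluid near a boundary, in *Free Boundary Problems (Trento, 2002)*, Birkhäuser, 2004.
- [Wu04] L. Wu, Estimate of spectral gap for continuous gas, *Ann. Inst. H. Poincaré Probab. Statist.* 40 (2004).
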